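# Unconditional rates of approach to equilibrium for the Boltzmann equation with large data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aoki and Golse showed that, under an entropy bound alone, a collisionless gas in a vessel cannot be guaranteed to relax faster than $1/\log t$. We prove that this rate holds, in time average, for the full nonlinear Boltzmann equation with cutoff. The result covers every renormalized solution satisfying the entropy inequality, with no assumption of smallness, regularity or positivity. The total time such a solution spends at $L^1$ distance more than $\delta$ from equilibrium is at most $e^{C/\delta}$. We treat thermal walls, specular and bounce-back reflection, and the torus. For hard spheres with a diffuse wall we prove a matching lower bound. For thermal walls we also show that upper bounds on the density and the collision frequency imply exponential decay of the entropy.

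## 1. Introduction

### 1.1 Setting

Let $d\ge2$. Let $\Omega$ be the torus $\mathbb R^d/\mathbb Z^d$, or a bounded connected $C^2$ domain with outer normal $n$. We study
$$\mathcal TF=Q(F,F)=\iint B(z,\sigma)\,(F'F'_*-FF_*)\,dv_*\,d\sigma,\qquad \mathcal T=\partial_t+v\cdot\nabla_x .$$
Here $z=v-v_*$, and $v',v'_*=\frac{v+v_*}2\pm\frac{|z|}2\sigma$. The kernel $B\ge0$ depends on $|z|$ and $\hat z\cdot\sigma$. We write $Q^\pm$ for the gain and loss terms, and
$$\bar B=\int B\,d\sigma,\qquad \nu=\bar B*_vF,\qquad \rho=\int F\,dv .$$
The volume, total mass and wall temperature are normalized to $1$. Changing the mass or the Knudsen number multiplies $B$ by a constant. Put
$$M=(2\pi)^{-d/2}e^{-|v|^2/2},\qquad g=F/M,\qquad d\pi=M\,dx\,dv .$$

Call a collision *wide* if $|\hat z\cdot\sigma|\le\frac12$. We use two hypotheses on the kernel.

* **(B1)** $(\bar B*M)(v)\le\Lambda(1+|v|^2)$.
* **(B2)** $B\ge b_0\min(|z|,|z|^{-1})^k$ on wide collisions, for some $b_0>0$ and $k\ge0$.

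Both hold for hard spheres and for the usual cutoff hard and soft potentials.

On $\partial\Omega$ we impose Maxwell's condition with constant accommodation coefficient $\alpha\in[0,1]$:
$$g(t,x,v)=(1-\alpha)\,g(t,x,\mathcal Rv)+\alpha j(t,x)\quad(v\cdot n<0),\qquad j=\sqrt{2\pi}\int_{v\cdot n>0}gM\,v\cdot n\,dv .$$
Here $\mathcal R$ is specular reflection or $v\mapsto-v$. With $h(s)=s\log s-s+1$, define
$$H(t)=\int h(g(t))\,d\pi,\qquad D(f)=\frac14\iiint B\,(f'f'_*-ff_*)\log\frac{f'f'_*}{ff_*}\,dv\,dv_*\,d\sigma,$$
$$\mathcal D(t)=\int_\Omega D(F)\,dx+\alpha\int_{\partial\Omega}\int_{v\cdot n>0}\Big(g\log\frac gj-g+j\Big)M\,v\cdot n\,dv\,dS .$$

A **solution** is a renormalized solution $F\ge0$ of constant total mass $1$, whose traces satisfy the boundary condition almost everywhere, and for which
$$H(t)+\int_0^t\mathcal D\,ds\le H_0:=H(0)<\infty\qquad(t\ge0).\tag{1.1}$$
The renormalized equation implies that $F$ is absolutely continuous along almost every free trajectory, with derivative $Q(F,F)$. The traces are the endpoint values. We use the equation only in this form.

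Such solutions exist for all data of finite entropy, for the usual cutoff kernels. This is due to DiPerna–Lions [DL], and to Mischler [Mi] in smooth domains; see [JLM, Theorem 2.1] for the form (1.1). Conservation of total mass passes to the weak $L^1$ limits in these constructions.

### 1.2 What was known

For $B=0$, Aoki and Golse [AG, Proposition 3.2] proved that a decay estimate whose right side is $E(t)$ times the entropy requires $E(t)\gtrsim1/\log t$. For bounded data the collisionless problem has since been settled, with rate essentially $t^{-d}$ [KLT, BF, Be].

The question behind [AG], which goes back to Cercignani, is the speed of relaxation of the nonlinear gas. There are three kinds of results.

* **Arbitrary data, no rate.** Renormalized solutions approach Maxwellians, by compactness arguments [De, Li, AN].
* **Rates near equilibrium.** See [Gu], and [DW] for large amplitudes that are small in $L^2$.
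* **Rates under unproved a priori bounds.** Desvillettes–Villani [DV] obtain $O(t^{-\infty})$ from uniform smoothness, moment and lower bounds. Villani [Vi] treats thermal walls, and [GMM] obtains an exponential rate on the torus. The most recent results, also on the torus, assume a bound on $\int W(v)\sup_xF\,dv$ for a suitable weight $W$ [HJKLP], or pointwise bounds $ae^{-b|v|^2}\le F\le C\langle v\rangle^{-m}$ [Le].

To my knowledge, no rate, even in time average, was known for general large data in dimension $d\ge2$.

### 1.3 Results

**Theorem 1 (thermal wall).** *Let $\Omega$ be a bounded domain, let $\alpha>0$, and assume (B1). Put $N=(1+\Lambda)(1+H_0)/\alpha$. Every solution satisfies, for all $\delta>0$ and $T\ge2$,*
$$\big|\{t\ge0:\|F(t)-M\|_{L^1}>\delta\}\big|\le C_\Omega\,NH_0\,\delta^{-4}e^{32H_0/\delta},\tag{1.2}$$
$$\frac1T\int_0^T\|F(t)-M\|_{L^1}\,dt\le\frac{64H_0}{\log T}+\frac{C_\Omega(1+NH_0)}{T^{1/10}} .\tag{1.3}$$

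No lower bound on $B$ is needed, so these estimates are uniform in the collisionless limit.

**Theorem 2 (sharpness for hard spheres).** *Let $\Omega\subset\mathbb R^3$ be smooth, $\alpha=1$, and $B=\kappa|z|$ with $0<\kappa\le\kappa_0$. For every $T\ge T_0(\Omega,\kappa_0)$ there is a solution with $H_0\le13\log T$ and $\|F(t)-M\|_{L^1}\ge1$ on $[0,T]$.*

So the worst-case relaxation time is exponential in the entropy. The two theorems also determine the optimal uniform rate.

**Corollary.** *For $B=|z|$ and a diffuse wall as in Theorem 2, consider all solutions of mass $m\le1$ with $\iint F(0)\log\frac{F(0)}{mM}\le1$. As $T\to\infty$,*
$$\sup_F\ \frac1T\int_0^T\|F(t)-mM\|_{L^1}\,dt\ \asymp\ \frac1{\log T}.$$

*Proof.* $F/m$ is a normalized solution with kernel $m|z|$ and $H_0\le1/m$. The upper bound is trivial if $m\le1/\log T$, and follows from (1.3) otherwise. For the lower bound, use Theorem 2 with $\kappa=m=1/(13\log T)$. ∎

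Next consider an isolated gas, the setting of [DV]. Let $\mathcal E$ be the set of Maxwellians $\exp(a+(b+Sx)\cdot v+c|v|^2)$ of mass $1$, with $S$ skew-symmetric, that satisfy the boundary or periodicity condition. They are spatially uniform unless the wall is specular and has a rotational symmetry.

**Theorem 3 (isolated gas).** *Let $\Omega$ be the torus, or let $\alpha=0$. Assume (B1) and (B2). There is $C$, depending only on $\Omega,\Lambda,b_0,k$ and an upper bound for $H_0$, such that every solution satisfies, for all $\delta>0$ and $T\ge2$,*
$$\big|\{t\ge0:\operatorname{dist}_{L^1}(F(t),\mathcal E)>\delta\}\big|\le e^{C/\delta},\qquad \frac1T\int_0^T\operatorname{dist}_{L^1}(F(t),\mathcal E)\,dt\le\frac C{\log T}.$$

Finally, mild a priori bounds give rates at every time.

**Theorem 4.** *In the setting of Theorem 1, suppose that the entropy inequality also holds from almost every starting time.*

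*(a) If $\sup_t\int g\log^{1+s}(2+g)\,d\pi\le L$ for some $s>0$, then $H(t)\le C(\log t)^{-s}$ for $t\ge2$.*

*(b) If (B2) holds, $\rho\le L$ and $\nu\le L(1+|v|)$, then $H(t)\le Ce^{-ct}$.*

*The constants depend only on $\Omega,\alpha,H_0$ and the constants in the hypotheses.*

For hard spheres, the bounds in (b) amount to $\int(1+|v|)F\,dv\in L^\infty_{t,x}$. For Maxwell molecules they amount to $\rho\in L^\infty_{t,x}$. The proof gives a linear inequality (6.1) between entropy and time-integrated dissipation. Its instantaneous, spatially homogeneous analogue is Cercignani's conjecture, which is false [BC].

**Scope.** Theorems 1 and 3 bound the total time spent away from equilibrium. They do not bound the last such time, and I do not prove an unconditional rate at every time. Theorem 3 does not identify the temperature, since conservation of energy is not assumed. The data in Theorem 2 depend on $T$.

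**Method.** On a time window with small dissipation $\varepsilon$, we show that $F$ is close to an equilibrium outside a set of polynomially small $\pi$-measure. The entropy bound then limits the mass on that set to $O(1/|\log\varepsilon|)$. This avoids having to control the entropy itself by the dissipation.

The square-root estimates of Section 2 come from the theory of hydrodynamic limits (see [MS, JLM]). Chains of boundary chords appear in [Ev, BF]. Section 5 combines spreading of positivity [PW] with the self-correction idea of linearity testing [BLR]. Under pointwise bounds, a linear rigidity estimate was applied to $\log F$ in [Le].

## 2. Preliminaries

Balls are denoted $\mathbb B(w,r)$, and $\mathbb B_R=\mathbb B(0,R)$. For a time interval $I$, put $\varepsilon_I=\int_I\mathcal D\le H_0$.

**Flights.** A *flight* is a maximal free trajectory in $\Omega$. On the boundary, let $d\mu=M|v\cdot n|\,dv\,dS\,dt$. We use three standard forms of Liouville's theorem.

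* The map from the start of a flight to its end preserves $\mu$.
* $d\pi\,dt=d\mu\,ds$, where $s$ is time along the flight.
* For fixed $t$, the map from $(x,v)$ to the end of its flight is injective and carries $\pi$ to a restriction of $\mu$.

**Wide collisions.** For fixed $v$ and $\sigma$, the maps $v_*\mapsto v'$ and $v_*\mapsto v'_*$ are injective on wide collisions. Their Jacobians are $2^{-d}(1\mp\hat z\cdot\sigma)\ge2^{-d-1}$. Hence, for every $v$ and every $\varphi\ge0$,
$$\iint_{\rm wide}\big(\varphi(v_*)+\varphi(v')+\varphi(v'_*)\big)\,dv_*\,d\sigma\le C_d\int\varphi .\tag{2.1}$$

**Entropy.** Use $gy\le h(g)+e^y$ with $y=|v|^2/4$, and $h(g)\ge\frac12g\log g$ for $g\ge e^2$. At every time,
$$\iint(1+|v|^2)F\le C(1+H_0),\qquad \int_{g>K}g\,d\pi\le\frac{2H_0}{\log K}\quad(K\ge e^2).\tag{2.2}$$

**Dissipation.** Put
$$q=\iint B\big(\sqrt{F'F'_*}-\sqrt{FF_*}\big)^2dv_*\,d\sigma,\qquad \beta(s)=\frac s{1+s},\qquad u=\beta(g).$$
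We have $(a-b)\log(a/b)\ge4(\sqrt a-\sqrt b)^2$ and $|a-b|\le(\sqrt a-\sqrt b)^2+2\sqrt b\,|\sqrt a-\sqrt b|$. With Cauchy–Schwarz these give
$$\int q\,dv\le D(F),\qquad |Q(F,F)|\le q+2\sqrt{F\nu q}.\tag{2.3}$$
Therefore $M|\mathcal Tu|=|Q|/(1+g)^2\le q+\sqrt{M\nu q}$. By (B1) and (2.2), $\iint M\nu\,dx\,dv\le C\Lambda(1+H_0)$. So for $|I|\ge1$,
$$\int_I\!\int|\mathcal Tu|\,d\pi\,dt\le C\sqrt{(1+\Lambda)(1+H_0)\,|I|\,\varepsilon_I}.\tag{2.4}$$

At the wall, $g\log(g/j)-g+j\ge(\sqrt g-\sqrt j)^2$. An incoming value of $g$ lies between $j$ and the corresponding outgoing value. So for $\alpha>0$,
$$\int_{I\times\partial\Omega\times\mathbb R^d}(\sqrt g-\sqrt j)^2\,d\mu\le2\varepsilon_I/\alpha .\tag{2.5}$$

## 3. The thermal wall

Call $(x,y)\in\partial\Omega\times\partial\Omega$, $x\neq y$, a *chord* if the open segment between $x$ and $y$ lies in $\Omega$ and is transversal to $\partial\Omega$ at both ends. The set of chords is open and symmetric.

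**Lemma 3.1.** *There are $C,r_0>0$, depending only on $\Omega$, with the following property. Let $|I|\ge1$, let $p\in\{1,2\}$, and let $b$ be measurable on $I\times\partial\Omega$. Then some value $\bar b$ of $b$ satisfies*
$$\int_{I\times\partial\Omega}|b-\bar b|^p\le C|I|^p\int|b(\mathrm{start})-b(\mathrm{end})|^p\,d\mu .$$
*The last integral is over the flights with $|v|\ge r_0$ that start and end in $I$.*

*Proof.* Every $x\in\partial\Omega$ belongs to a chord. Indeed, by Sard's theorem the map $y\mapsto(y-x)/|y-x|$ on $\partial\Omega\setminus\{x\}$ has a regular value pointing strictly inward at $x$. Follow that ray to its first boundary point.

Hence the classes of the equivalence relation generated by chords are open, and so also closed. Suppose there were more than one. Split $\partial\Omega$ into two nonempty unions of classes. Since $\Omega$ is connected, some point of $\Omega$ is equidistant from the two parts. The largest ball in $\Omega$ centred there touches both parts, and two such contact points form a chord. This is a contradiction.

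Fix $x_0\in\partial\Omega$. Each $x$ is joined to $x_0$ by a chain of chords $x_0,\dots,x_m=x$ with $m\ge2$. Choose neighbourhoods $U_i$ of $x_i$ such that each $\overline{U_i}\times\overline{U_{i+1}}$ consists of chords. Finitely many of the final sets $U_m$ cover $\partial\Omega$, and we may use the same $U_0$ for all these chains. Let $\mathcal K$ be the compact symmetric set of chords so obtained. For later use, note that $\mathcal K$ joins every boundary point to a set of area at least $c$.

Let $|I|=1$. Given any two end times in $I$, the intermediate times for which all consecutive times differ by at least $1/5$ have measure at least $5^{1-m}$. Apply the triangle inequality along the chain and average over intermediate points and times:
$$\int_{I\times\partial\Omega}\int_{I\times U_0}|b(t,x)-b(s,y)|^p\le C\int_{\substack{(x,y)\in\mathcal K\\ t,s\in I,\ s-t\ge1/5}}|b(t,x)-b(s,y)|^p .$$
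On the right, put $v=(y-x)/(s-t)$, so that
$$dv=|(y-x)\cdot n_y|\,(s-t)^{-d-1}\,ds\,dS_y.\tag{3.1}$$
On this set $r_0\le|v|\le C$, and $d\mu$ is comparable to $dt\,dS_x\,ds\,dS_y$. Choosing a suitable $(s,y)$ on the left proves the lemma for $|I|=1$.

In general, cover $I$ by $O(|I|)$ unit intervals of bounded overlap, consecutive ones sharing at least half their length. Compare consecutive constants on the overlaps and sum. ∎

**Proof of Theorem 1.** Let $\tau\ge1$ and $I_i=[i,i+1+\tau]$ for integers $i\ge0$. Take $b=\beta(j)$. The function $s\mapsto\beta(s^2)$ is $1$-Lipschitz, so (2.5) gives
$$\int_{I_i\times\partial\Omega\times\mathbb R^d}|u-b|\,d\mu\le C\sqrt{N\tau\varepsilon_{I_i}} .$$
Along a flight,
$$|b(\mathrm{start})-b(\mathrm{end})|\le|u-b|(\mathrm{start})+\int|\mathcal Tu|\,ds+|u-b|(\mathrm{end}).$$
By (2.4) and Lemma 3.1, there is therefore $\bar b\in[0,1]$ with
$$\int_{I_i\times\partial\Omega\times\mathbb R^d}|u-\bar b|\,d\mu\le C\tau^{3/2}\sqrt{N\varepsilon_{I_i}} .$$

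Let $t\in[i,i+1]$. A particle with $|v|\ge\operatorname{diam}\Omega/\tau$ reaches the wall within $I_i$. The remaining velocities have $\pi$-measure at most $C\tau^{-2}$. Following trajectories forward and using (2.4) again, we get for almost every such $t$
$$\int|u(t)-\bar b|\,d\pi\le C\tau^{-2}+C\tau^{3/2}\sqrt{N\varepsilon_{I_i}} .$$
Replacing $\bar b$ by the mean of $u(t)$ costs at most a factor $2$. By Jensen's inequality this mean is at most $\beta(1)=\frac12$. Thus
$$\int\big(u(t)-\tfrac12\big)_+\,d\pi\le C_1\tau^{-2}+C_1\tau^{3/2}\sqrt{N\varepsilon_{I_i}},\qquad C_1=C_1(\Omega)\ge1.\tag{3.2}$$

Now $g-1=2(1+g)(u-\frac12)$. By (2.2), for $K\ge e^2$,
$$\|F(t)-M\|_{L^1}=2\int(g-1)_+\,d\pi\le8K\int\big(u-\tfrac12\big)_+\,d\pi+\frac{4H_0}{\log K}.$$
We may assume $\delta\le2$. Choose
$$K=e^{2+8H_0/\delta},\qquad \vartheta=\frac\delta{16K},\qquad \tau=(2C_1/\vartheta)^{1/2}.$$
If $\|F(t)-M\|_{L^1}>\delta$ on a subset of $[i,i+1]$ of positive measure, the left side of (3.2) exceeds $\vartheta$ there. This forces $\varepsilon_{I_i}\ge c\vartheta^2/(N\tau^3)$. But $\sum_i\varepsilon_{I_i}\le(\tau+2)H_0$. So the number of such $i$ is at most $CNH_0\tau^4\vartheta^{-2}\le CNH_0\vartheta^{-4}$, which is (1.2).

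For (1.3), take $\delta=64H_0/\log T+T^{-1/10}$. The exceptional set has measure at most $CNH_0T^{9/10}$, and on it the distance is at most $2$. ∎

## 4. A hard-sphere gas that stays cold

We prove Theorem 2. Constants depend only on $\Omega$ and $\kappa_0$, and $T$ is large. Fix a ball $\mathbb B(x_0,2r)\subset\Omega$ and put
$$\xi=T^{-4},\qquad M_\xi(v)=\xi^{-3}M(v/\xi).$$
Let $F(0)$ be the uniform probability density on $\mathbb B(x_0,r)\times\mathbb B_\xi$. Then $F(0)\le C_0M_\xi$ and $H_0=12\log T+O(1)$.

**Step 1: a cold approximate solution.** Let $V=c_1/T$ with $c_1<r$ small. Let $Q_V$ be the collision operator restricted to $|v|^2+|v_*|^2\le V^2$. Then
$$Q_V^+(M_\xi,M_\xi)=Q_V^-(M_\xi,M_\xi)\le CVM_\xi .$$
Consider $\mathcal TG=Q_V(G,G)$, $G(0)=F(0)$, in the whole space. Since $VT=c_1$ is small, the Duhamel map on $[0,T]$ is a contraction on
$$\big\{\,|G|\le2C_0M_\xi,\quad \operatorname{supp}G(t)\subset\{|x-x_0|\le r+Vt,\ |v|\le V\}\,\big\}.$$
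Its fixed point $G$ vanishes near the wall. The error $Z=Q(G,G)-Q_V(G,G)$ involves only collisions with $|v|^2+|v_*|^2>V^2$, and $V^2/\xi^2=c_1^2T^6$. Hence
$$|Z|\le e^{-cT^6}M.\tag{4.1}$$

**Step 2: a weight.** For $0\le t\le T$, let
$$E=\exp\Big(-\Big(\frac12-\frac t{4T}\Big)|v|^2\Big),\qquad \Psi=M_\xi+E .$$
We claim that
$$Q^\pm(\Psi,\Psi)\le C(\xi^{-1}+|v|)\Psi.\tag{4.2}$$
This is clear for $Q^-$. It is also clear for $Q^+(M_\xi,M_\xi)$ and $Q^+(E,E)$, which equal the corresponding loss terms. The two mixed gain terms are equal, and Carleman's representation gives
$$Q^+(M_\xi,E)(v)=C\kappa\int\frac{M_\xi(v')}{|v-v'|}\int_{v+(v'-v)^\perp}E(v'_*)\,dv'_*\,dv' .$$
Here $E(v'_*)=E(v)E(v_*)/E(v')$, and $v_*=v'+v'_*-v$ runs over a plane. So this term is at most
$$CE(v)\int\frac{M_\xi(v')\,e^{|v'|^2/2}}{|v-v'|}\,dv'\le C\xi^{-1}E(v).$$

**Step 3: a linear estimate.** Let $\lambda=A/\xi$ with $A\ge1$, and let $\|f\|=\sup|f|/(e^{\lambda t}\Psi)$. Consider $\mathcal Tf=S$, $f(0)=0$, with diffuse reflection. We claim that
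$$|S|\le(\xi^{-1}+|v|)e^{\lambda t}\Psi\quad\Longrightarrow\quad\|f\|\le CA^{-1/2}.\tag{4.3}$$

We have $|v|M_\xi\le\xi^{-1}M_\xi+E$ and $\lambda+|v|^2/(4T)\ge c\sqrt A\,(\xi^{-1}+|v|)$. Therefore $|S|\le CA^{-1/2}\partial_t(e^{\lambda t}\Psi)$. The integral of $S$ along the current flight is thus at most $CA^{-1/2}e^{\lambda t}\Psi$.

The wall flux $j$ of $f$ solves $j=\mathcal Jj+j_S$, where $|j_S|\le CA^{-1/2}e^{\lambda t}$ and
$$\mathcal Jj(t,x)=\sqrt{2\pi}\int_{v\cdot n>0}\mathbf 1_{t_b<t}\;j(t-t_b,x-t_bv)\,M\,v\cdot n\,dv .$$
Here $t_b$ is the backward exit time. The interior ball condition gives $t_b\ge c\,v\cdot n/|v|^2$. By dominated convergence, $\mathcal Je^{\lambda t}\le\frac12e^{\lambda t}$ for large $\lambda$. The Neumann series then yields a solution with $|j|\le CA^{-1/2}e^{\lambda t}$. Since $M\le\Psi$, (4.3) follows. Because $\mathcal J$ is positive, (4.3) also holds for nonnegative subsolutions of finite norm.

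**Step 4: the solution.** We seek $F=G+f$, where $f(0)=0$ and
$$\mathcal Tf=Q(G,f)+Q(f,G)+Q(f,f)+Z .$$
On the ball $\|f\|\le\xi e^{-\lambda T}$ we have $|f|\le\xi\Psi$. By (4.2) and (4.3), the fixed-point map has Lipschitz constant at most $\frac12$ there, once $A$ is a large constant. It preserves the ball by (4.1), because $\lambda T=AT^5\ll T^6$. This gives a solution with $|F|\le C\Psi$.

Its negative part satisfies
$$\mathcal TF_-\le2Q^+(|F|,F_-)+Q^-(F_-,|F|)$$
and is a subsolution of the boundary condition. Hence $\|F_-\|\le\frac12\|F_-\|$, so $F\ge0$.

Since $F\le C_\xi e^{-|v|^2/4}$, Green's formula gives conservation of mass. To obtain (1.1), apply it to $h(g+s)$ with $s>0$. The collision term is $-\int D(F+sM)\,dx+O(s|\log s|)$, and Fatou's lemma applies as $s\to0$. We continue $F$ beyond time $T$ by the existence theorem.

On $[0,T]$, the mass of $F$ in $\{|v|>V\}$ is $O(\xi)$, while that of $M$ tends to $1$ as $T\to\infty$. Hence $\|F(t)-M\|_{L^1}\ge1$. ∎

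## 5. The isolated gas

In this section, constants depend only on the quantities listed in Theorem 3 and on any parameters displayed. An *invariant* is a function $\ell(v)=a+b\cdot v+c|v|^2$. We allow $\log0=-\infty$.

### 5.1 Estimates in velocity

Let $f=f(v)\ge0$, and define $q$ from $f$ as in Section 2.

**Lemma 5.1 (self-correction).** *There is $\theta=\theta(d)\in(0,1)$ with the following property. Let $\ell$ be an invariant and $a>0$. Suppose $|\log f-\ell|\le a$ on $\mathbb B(w,r)$, outside a fraction $\theta$ of this ball. Then $|\log f-\ell|\le4a$ on $\mathbb B(w,1.1r)$, outside a set of measure at most*
$$C\max(r,r^{-1})^{k+d}\,\exp\Big(2a+2\sup_{\mathbb B(w,r)}|\ell|\Big)\,\frac{D(f)}{\min(a,1)^2}.$$

*Proof.* For $v\in\mathbb B(w,1.1r)$, let $\mathcal C_v$ be the set of wide collisions $(v_*,\sigma)$ with $r/4\le|z|\le r$ and $v_*,v',v'_*\in\mathbb B(w,r)$. Then $|\mathcal C_v|\ge c_dr^d$. To see this, normalize to $w=0$, $r=1$, and write $v=se$ with $|e|=1$ and $0\le s\le1.1$. Take $v_*=v-e/2$ and $\sigma\perp e$. Then $|v_*|\le0.6$ and $|v'|^2=|v'_*|^2\le0.785$, so a neighbourhood of fixed size of this collision lies in $\mathcal C_v$.

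Put $\psi=\log f-\ell$. By (2.1), if $\theta$ is small, then $|\psi_*|,|\psi'|,|\psi'_*|\le a$ on at least half of $\mathcal C_v$. This holds for every $v\in\mathbb B(w,1.1r)$.

If $|\psi(v)|>4a$, then on this half
$$\Big|\log\frac{ff_*}{f'f'_*}\Big|>a,\qquad f'f'_*\ge e^{-2a-2\sup|\ell|}.$$
By (B2), $q(v)\ge c\,r^d\min(r,r^{-1})^ke^{-2a-2\sup|\ell|}\min(a,1)^2$. Conclude with $\int q\le D(f)$. ∎

**Corollary 5.2.** *Let $A\ge1$, $D(f)\le\eta$ and $\eta^{1/4}\le a\le1$. Let the coefficients of $\ell$ be bounded by $A$. Suppose $|\log f-\ell|\le Aa$ outside a fraction $\theta$ of some ball of radius at least $1/A$ contained in $\mathbb B_A$. Then, for every $R$, we have $|\log f-\ell|\le C_{A,R}\,a$ on $\mathbb B_R$ outside a set of measure $C_{A,R}\,\eta^{1/2}$.*

*Proof.* Apply Lemma 5.1 a bounded number of times. Each exceptional set has measure at most $C\eta/a^2\le C\eta^{1/2}$. For small $\eta$ this is less than a fraction $\theta$ of the current ball, so the iteration continues. For other $\eta$ the claim is trivial. ∎

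To start this iteration we use the smoothing property of the gain term [Li], in the form proved in [BD]. If the kernel is a bounded function of $\hat z\cdot\sigma$ alone, and $|\varphi|\le1$ is supported in $\mathbb B_R$, then $\|Q^+(\varphi,\varphi)\|_{H^{(d-1)/2}}\le C_R$.

**Lemma 5.3.** *Given $\kappa>0$ and $R$, there are $A$ and $\eta_0>0$ such that the following holds. Suppose*
$$\int f\le1/\kappa,\qquad|\{f\ge\kappa\}\cap\mathbb B_R|\ge\kappa,\qquad D(f)\le\eta_0 .$$
*Then $|\log f|\le A$ outside a fraction $\theta$ of some ball of radius at least $1/A$ contained in $\mathbb B_A$.*

*Proof.* Let $S=\{f\ge\kappa\}\cap\mathbb B_R$ and
$$G(v)=\iint_{\rm wide}\mathbf 1_S(v')\mathbf 1_S(v'_*)\,dv_*\,d\sigma .$$
Then $G$ is supported in $\mathbb B_{2R}$ and $\int G\ge c\kappa^2$. By smoothing, $\|G(\cdot+y)-G\|_{L^1}\le C|y|^{1/2}$.

Let $G_r(w)$ be the mean of $G$ on $\mathbb B(w,r)$, and let $o_r(w)$ be the mean of $|G-G_r(w)|$ on that ball. Then $\int G_r=\int G$ and $\int o_r\le Cr^{1/2}$. Fix $r\le1$ so small that $\int(G_r-8o_r/\theta)\ge\frac12\int G$. Some $w\in\mathbb B_{2R+1}$ then satisfies
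$$G_r(w)\ge2c_1+8o_r(w)/\theta,\qquad c_1=c_1(\kappa,R)>0.$$
By Markov's inequality, $G\ge c_1$ outside a fraction $\theta/4$ of $\mathbb B(w,r)$.

Take $v$ with $G(v)\ge c_1$. From the collisions counted by $G(v)$, discard those with $|z|<1/K$ or $f(v_*)>K$. For $K=K(\kappa,R)$ large, a set of measure $c_1/2$ remains. On it $f'f'_*\ge\kappa^2$ and $B\ge c$. So $f(v)\le\kappa^2/(4K)$ implies $q(v)\ge c$, and such $v$ have measure at most $CD(f)$.

This gives the lower bound on $f$ outside a fraction $\theta/2$, if $\eta_0$ is small. Markov's inequality gives an upper bound outside another fraction $\theta/2$. ∎

### 5.2 A linear rigidity estimate

Let $\mathcal P$ be the finite-dimensional space of polynomials
$$P=a+(b+Sx)\cdot v+c|v|^2+b_1\cdot(x-tv)+c_1\,v\cdot(x-tv)+c_2|x-tv|^2,\tag{5.1}$$
with $S$ skew-symmetric. Each $P$ is an invariant in $v$ and satisfies $\mathcal TP=0$.

For $X=(t,x)$ and $Y=(s,y)$, put $v_{XY}=(y-x)/(s-t)$. Fix $W=(0,1)\times\mathbb B(x_0,r)$ with $r\le1/8$. For $\psi\in L^2(W\times\mathbb B_1)$, define
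$$N_C(\psi)^2=\int_W\iiint|z|^k\,|\psi+\psi_*-\psi'-\psi'_*|^2\,dv\,dv_*\,d\sigma\,dX,$$
$$N_T(\psi)^2=\iint_{W\times W,\ |v_{XY}|<1}|\psi(X,v_{XY})-\psi(Y,v_{XY})|^2\,dX\,dY .$$
The first integral is over wide collisions with all four velocities in $\mathbb B_1$. Both seminorms are bounded on $L^2$; for $N_T$, use $dY=|s-t|^d\,ds\,dv$.

**Lemma 5.4.** $\operatorname{dist}_{L^2}(\psi,\mathcal P)\le C_r\big(N_C(\psi)+N_T(\psi)\big)$.

*Proof.* We use Peetre's lemma twice. It says that if $\mathsf A$ is a bounded operator on a Hilbert space and $\|\psi\|\le C\|\mathsf A\psi\|+\|\mathsf K\psi\|$ with $\mathsf K$ compact, then $\operatorname{dist}(\psi,\ker\mathsf A)\le C'\|\mathsf A\psi\|$.

First work in $L^2(\mathbb B_1)$. Average the identity
$$\psi(v)=(\psi'+\psi'_*-\psi_*)+(\psi+\psi_*-\psi'-\psi'_*)$$
over the set $\mathcal C_v$ of Lemma 5.1. By (2.1), the first bracket gives an integral operator with bounded kernel, which is compact.

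Suppose the second bracket vanishes on all wide collisions in $\mathbb B_1$. Mollify $\psi$, and test on collisions whose four velocities form a small square. This gives $e\cdot(\nabla^2\psi)e'=0$ whenever $e\perp e'$. So $\nabla^2\psi$ is a scalar function times the identity, and symmetry of third derivatives makes that scalar constant. Thus $\psi$ is an invariant.

Now let $\ell(X,\cdot)$ be the orthogonal projection of $\psi(X,\cdot)$ onto the invariants. Peetre's lemma gives
$$\|\psi-\ell\|_{L^2}\le CN_C(\psi),\qquad N_T(\ell)\le N_T(\psi)+CN_C(\psi).$$

Next let $W_X=\{Y\in W:|s-t|\ge\frac14\}$. For each such $s$, the velocities $v_{XY}$ fill a ball of radius at least $r$ inside $\mathbb B_1$. So the quadratic form $p\mapsto\int_{W_X}p(v_{XY})^2\,dY$ is positive definite on invariants, uniformly in $X$. Inverting its Gram matrix gives a bounded kernel $\mathsf k(X,Y)$, with values in the invariants, such that
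$$p=\int_{W_X}\mathsf k(X,Y)\,p(v_{XY})\,dY\qquad\text{for every invariant }p.$$
Apply this to $p=\ell(X,\cdot)$, and replace $\ell(X,v_{XY})$ by $\ell(Y,v_{XY})$. We obtain $\|\ell-\mathsf K\ell\|\le CN_T(\ell)$, where $\mathsf K$ is Hilbert–Schmidt on $L^2(W;\mathbb R^{d+2})$.

It remains to identify the kernel of $N_T$. If $\ell=\mathbf a+\mathbf b\cdot v+\mathbf c|v|^2$ and $N_T(\ell)=0$, then $\mathcal T\ell=0$ in distributions. This means
$$\nabla\mathbf c=0,\qquad\partial_i\mathbf b_j+\partial_j\mathbf b_i=-2\dot{\mathbf c}\,\delta_{ij},\qquad\partial_t\mathbf b=-\nabla\mathbf a,\qquad\partial_t\mathbf a=0 .$$
Hence $\mathbf b=-\dot{\mathbf c}(t)x+S(t)x+b(t)$ with $S$ skew-symmetric. Since $\partial_t\mathbf b$ is a time-independent gradient, $\mathbf c$ is quadratic, $S$ is constant and $b$ is affine. Then $\mathbf a$ is determined up to a constant, and $\ell\in\mathcal P$. ∎

### 5.3 Windows of small dissipation

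**Proposition 5.5.** *There are $\varepsilon_0,C>0$ such that the following holds. If $|I|=1$, $0<\varepsilon\le\varepsilon_0$ and $\varepsilon_I\le\varepsilon$, then some $\mathcal M\in\mathcal E$ satisfies*
$$\|F(t)-\mathcal M\|_{L^1}\le C/|\log\varepsilon|\qquad\text{for almost every }t\in I.$$

*Proof.* Translate so that $I=(0,1)$. In the periodic case, Steps 1–5 are carried out for the lift of $F$ to the cube $(0,2)^d$, which we also call $\Omega$. Put $\phi=\log F$ and $\eta=\varepsilon^{1/4}$.

Let $\omega(X,v)$ be the integral of $|\mathcal Tu|$ over the part within $I$ of the flight through $(X,v)$. By (2.4), $\int_I\int\omega\,d\pi\,dt\le C\sqrt\varepsilon$. Call $X$ *regular* if
$$D(F(X,\cdot))+\int\omega(X,v)M\,dv\le\eta .$$
The points that are not regular have measure at most $C\eta$.

Note that $u$ is the logistic function of $\phi-\log M$. So if $(X,v)$ and $(Y,v)$ lie on one flight, $|v|\le R$ and $|\phi(Y,v)|\le A$, then
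$$\min\big(1,|\phi(X,v)-\phi(Y,v)|\big)\le C_{A,R}\,\omega(X,v).\tag{5.2}$$

Let $U\subset I\times\Omega$, let $P\in\mathcal P$ have coefficients bounded by a constant, and let $\eta^{1/4}\le a\le1$. We write "$\phi=P+O(a)$ on $U$" if, for every $R$,
$$\big|\{(X,v)\in U\times\mathbb B_R:\ |\phi-P|>C_Ra\}\big|\le C_R\,\eta^{1/2}.$$
The constants $C_R$ may increase a bounded number of times. A *cylinder* is the product of a time interval and a ball contained in $\Omega$.

**Step 1: $\phi=O(1)$ on a set of measure at least $c$.** By (2.2), there are constants $R,K$ such that at each time half of the mass lies in $\{|v|\le R,\ g\le K\}$. Hence $\{(X,v):|v|\le R,\ F\ge c\}$ has measure at least $c$.

By Fubini and Markov, for a small constant $\kappa$, there is a set $U_0$ of regular points, with $|U_0|\ge c$, at which $F(X,\cdot)$ satisfies the hypotheses of Lemma 5.3. Corollary 5.2, with $\ell=0$ and $a=1$, gives $\phi=O(1)$ on $U_0$.

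**Step 2: $\phi=O(1)$ on most of a cylinder.** Cover all of $\Omega$ except a thin boundary layer by finitely many balls in $\Omega$. For one such ball $\mathbb B$ and one quarter $J_0$ of $I$, the set $U_1=U_0\cap(J_0\times\mathbb B)$ has measure at least $c$. Let $J_1$ be a quarter of $I$ at distance $\frac14$ from $J_0$, and let $W_1=J_1\times\mathbb B$.

Change variables from $x$ to $v_{XY}$. By Step 1, the pairs $(X,Y)\in W_1\times U_1$ with $|\phi(Y,v_{XY})|>C$ have measure at most $C\eta^{1/2}$. So every $X\in W_1$ outside a set of measure $C\eta^{1/2}$ is regular and satisfies $|\phi(Y,v_{XY})|\le C$ for half of the points $Y\in U_1$.

For such an $X$, a suitable time slice of these points $Y$ gives a bounded set of velocities of measure at least $c$. By (5.2), $|\phi(X,v)|\le C+1$ on that set, outside measure $C\eta$. Also, $\rho(X)\le C$ outside a fraction $\theta/8$ of $W_1$. Lemma 5.3 and Corollary 5.2 now give $\phi=O(1)$ on a subset of $W_1$ that omits a fraction at most $\theta/4$.

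**Step 3: propagation.** *Suppose $\phi=P+O(a)$ on a subset $W'$ of a cylinder $J\times\mathbb B$ of fixed size, where $J$ is a quarter of $I$, and $W'$ omits a fraction at most $\theta/4$. Then $\phi=P+O(a)$ on $I\times\Omega$.*

We first prove one step, for any interval $J$ of fixed length. Let $U$ be the set of $X=(t,x)$ such that $\operatorname{dist}(t,J)\ge\frac18$ and all segments from $x$ to $\mathbb B$ lie in $\Omega$.

As in Step 2, every $X\in U$ outside a set of measure $C\eta^{1/2}$ is regular and satisfies $|\phi-P|(Y,v_{XY})\le Ca$ for all $Y\in J\times\mathbb B$ outside a fraction $\theta/2$. Choose a time slice on which the exceptional fraction is at most $\theta/2$. Its velocities $v_{XY}$ fill a ball of radius at least $c$ in a fixed bounded set.

We have $P(X,v_{XY})=P(Y,v_{XY})$. By (5.2), the non-exceptional velocities satisfy $|\phi(X,v)-\phi(Y,v)|\le a$ outside a set of measure $C\eta/a\le C\eta^{3/4}$. Thus $|\phi-P|(X,\cdot)\le Ca$ outside a fraction $\theta$ of that ball. Corollary 5.2 with $\ell=P(X,\cdot)$ gives $\phi=P+O(a)$ on $U$.

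We can now repeat this step from any cylinder of fixed size in $U$. Using short time intervals, two more steps cover $I\times\mathbb B$. From there we reach $I\times O$ for any $O\subset\Omega$ that is star-shaped with respect to a ball in $\mathbb B$. Chains of overlapping balls then reach any ball in $\Omega$. Finally, a bounded Lipschitz domain is a finite union of sets each star-shaped with respect to a ball. This proves the claim.

In particular, $\phi=O(1)$ on $I\times\Omega$.

**Step 4: finding $P$.** Fix a cylinder $W\subset I\times\Omega$ as in Lemma 5.4. On $W\times\mathbb B_1$, let $\tilde\phi$ be $\phi$ truncated at $\pm C$. It differs from $\phi$ on a set of measure at most $C\eta^{1/2}$.

The collisions involving that set contribute $O(\eta^{1/2})$ to $N_C(\tilde\phi)^2$. The others contribute $O(\varepsilon)$, by (B2) and (2.3). Since $\tilde\phi$ is a bounded Lipschitz function of $u$, we also have $N_T(\tilde\phi)^2\le C\sqrt\varepsilon$. Lemma 5.4 gives $P\in\mathcal P$, with bounded coefficients, such that
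$$\|\tilde\phi-P\|^2_{L^2(W\times\mathbb B_1)}\le C\eta^{1/2}.$$

Put $\zeta=\eta^{1/8}$. Every $X\in W$ outside a set of measure $C\eta^{1/4}$ is regular and has $|\phi-P|\le\zeta$ outside a fraction $\theta$ of $\mathbb B_1$. Corollary 5.2 and Step 3 give
$$\phi=P+O(\zeta)\quad\text{on }I\times\Omega.\tag{5.3}$$

**Step 5: the boundary condition.** Let $w=|u-\beta(e^P/M)|$. Then
$$w\le\min(1,|\phi-P|),\qquad|\mathcal Tw|\le|\mathcal Tu|.$$
In a vessel, extend $n$ to a $C^1$ field on $\overline\Omega$. Apply Green's formula to $w$ with the test function $t(1-t)(v\cdot n)\mathbf 1_{|v|<1}$. By (5.3) and (2.4),
$$\int_{I\times\partial\Omega\times\mathbb B_1}t(1-t)(v\cdot n)^2\,w\le C\zeta .$$
At the wall, $u$ is invariant under $\mathcal R$. Since $P$ is bounded on this set,
$$\int_{I\times\partial\Omega\times\mathbb B_1}t(1-t)(v\cdot n)^2\,|P(t,x,v)-P(t,x,\mathcal Rv)|\le C\zeta .$$
In the periodic case, (5.3) gives directly
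$$\sum_i\int_{I\times(0,1)^d\times\mathbb B_1}|P(t,x+e_i,v)-P(t,x,v)|\le C\zeta .$$

In either case the left side is a seminorm on the finite-dimensional space $\mathcal P$. So we can change the coefficients of $P$ by $O(\zeta)$ to make it satisfy the boundary or periodicity condition exactly. Then (5.3) still holds, and we redefine $w$ with this $P$.

This $P$ has $b_1=c_1=c_2=0$ in (5.1). On the torus, this is because a periodic polynomial is independent of $x$. In a vessel, the field $b+Sx-tb_1+(c_1-2c_2t)x$ must be tangent to $\partial\Omega$ for all $t\in I$. The divergence theorem gives $c_1=c_2=0$, and then $b_1\cdot n\equiv0$ gives $b_1=0$. Thus
$$P=a+(b+Sx)\cdot v+c|v|^2.$$

For any fixed $R_1$ and small $\varepsilon$, (5.3) and the mass bound give $\int_{\Omega\times\mathbb B_{R_1}}e^P\le2|\Omega|$. By Jensen's inequality this integral is at least $|\Omega|\,|\mathbb B_{R_1}|\,e^{a-c_-R_1^2}$, where $c_-=\max(-c,0)$. Since $a$ is bounded, a large constant $R_1$ yields $c\le-R_1^{-2}$. Therefore $G=e^P/M$ satisfies $\int h(G)\,d\pi\le C$.

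**Step 6: large velocities and conclusion.** By (5.3), every $X$ outside a set of measure $C\eta^{1/2}$ is regular and has $|\phi-P|\le C\zeta$ outside a fraction $\theta$ of $\mathbb B_1$. At such a point, iterate Lemma 5.1 up to the radius $R=(\gamma|\log\eta|)^{1/2}$.

If $\gamma$ is a small constant, each exceptional set has measure at most $Ce^{CR^2}\eta/\zeta^2\le\eta^{1/2}$, so the iteration continues. Since $4<1.1^{15}$, the final error is at most $CR^{15}\zeta$. Also $\pi(|v|>R)\le Ce^{-R^2/4}$. Hence, for a constant $\gamma'\in(0,\frac12)$,
$$\int_I\!\int w\,d\pi\,dt\le C\varepsilon^{\gamma'} .$$

The function $w$ satisfies the reflection or periodicity condition. So the total variation of $t\mapsto\int w\,d\pi$ on $I$ is at most $\int_I\int|\mathcal Tu|\,d\pi\,dt\le C\sqrt\varepsilon$. It follows that $\int w(t)\,d\pi\le C\varepsilon^{\gamma'}$ for almost every $t\in I$.

Finally,
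$$|g-G|\le(1+K)^2w+g\mathbf 1_{g>K}+G\mathbf 1_{G>K}.$$
Take $K=\varepsilon^{-\gamma'/4}$, and apply the entropy estimate in (2.2) to both $g$ and $G$. This gives $\|F(t)-e^P\|_{L^1}\le C/|\log\varepsilon|$. Normalizing the mass of $e^P$ at most doubles the error. ∎

**Proof of Theorem 3.** We may assume $\delta\le2$. Put $\varepsilon=\min(\varepsilon_0,e^{-C/\delta})$, with $C$ from Proposition 5.5. By (1.1), at most $H_0/\varepsilon$ of the intervals $[i,i+1]$ have dissipation greater than $\varepsilon$. On all the others, the distance to $\mathcal E$ is at most $\delta$ almost everywhere. Since $H_0/\varepsilon\le e^{C'/\delta}$, the first estimate follows. Taking $\delta=2C'/\log T$ gives the second. ∎

## 6. Rates at every time

**Proof of Theorem 4(a).** Let $t$ be large and $\tau=K=t^{1/8}$. Some integer $i\le t/2$ has $\varepsilon_{I_i}\le C\tau/t$. By (3.2), $\int(u-\frac12)_+\,d\pi\le Ct^{-1/4}$ at almost every time in $[i,i+1]$.

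We have $h(g)\le1-g$ for $g\le1$, and $h(g)\le(g-1)\log g$ for $g\ge1$. Also $\int(1-g)_+\,d\pi=\int(g-1)_+\,d\pi$. Splitting at $g=K$, we find at those times
$$H\le\int(g-1)_+(1+\log g)\,d\pi\le CKt^{-1/4}\log K+C(\log K)^{-s}\le C(\log t)^{-s}.$$
The entropy inequality carries this bound to time $t$. ∎

**Proof of Theorem 4(b).** By (2.2), we can fix $r\le\min(r_0,\frac12)$ so that $\{|v|<r\}$ carries at most half the mass of $M$ and of every $F(t)$. Call $v$ *fast* if $|v|\ge r$, and *slow* otherwise. Put $\tau=1+\operatorname{diam}\Omega/r$. We prove that, for $t_0\ge3\tau$,
$$\int_{t_0}^{t_0+1}H\,dt\le C\int_{t_0-3\tau}^{t_0+3\tau}\mathcal D\,dt .\tag{6.1}$$
Call these two intervals $J$ and $I$, and let $\varepsilon=\varepsilon_I$. Since $H\le H_0$, we may assume that $\varepsilon$ is small. In this proof, $w=\sqrt g$.

**Step 1: fast velocities.** A fast flight lasts at most $\tau$ and has $\int\nu\,ds\le C$. Since $\mathcal Tg\ge-\nu g$, along such a flight
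$$g(\text{later})\ge c\,g(\text{earlier}).\tag{6.2}$$
Let $\tilde q=q/M$, and let $Y$ be any number greater than $\int\tilde q\,ds$ over the flight. By (2.3),
$$\big|\mathcal T\sqrt{g+Y}\big|\le\frac{\tilde q}{2\sqrt Y}+\sqrt{\nu\tilde q}.$$
Integrating gives $(\operatorname{osc}w)^2\le C\int\tilde q\,ds$ on the flight.

Combine this with (2.5) and Lemma 3.1, for $p=2$ and $b=\sqrt j$. Then follow trajectories forward as in Section 3. We obtain a constant $\bar w\ge0$ with
$$\int_{I\times\partial\Omega}(\sqrt j-\bar w)^2\le C\varepsilon,\qquad\int_{|v|\ge r}(w(t)-\bar w)^2\,d\pi\le C\varepsilon\quad\text{for a.e. }t\in J.\tag{6.3}$$
By the choice of $r$, $\frac12\le\bar w\le2$.

**Step 2: pointwise bounds.** By (6.3), $j\ge1/16$ on $I\times\partial\Omega$ outside a set of measure $C\varepsilon$. Incoming values satisfy $g\ge\alpha j$. Using (6.2), (3.1) and the chords $\mathcal K$ of Lemma 3.1, we get
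$$j(t,x)\ge c\int_{t-1}^{t-1/5}\int_{(y,x)\in\mathcal K}j(s,y)\,dS_y\,ds\ge c'$$
for almost every $(t,x)$ with $[t-1,t]\subset I$. By (6.2) again,
$$g\ge c\qquad\text{for }t\in J\text{ and fast }v.\tag{6.4}$$

We also have $j\le C$ almost everywhere. Indeed, let $a$ be small, and consider the particles emitted from $[t,t+a]\times(\partial\Omega\cap\mathbb B(x,a))$ with $|v|\le1$ and $v\cdot n\le-\frac12$. At times in $[t+a,t+2a]$, their free trajectories are still in $\Omega\cap\mathbb B(x,3a)$. By (6.2) and $\rho\le L$, the integral of $j$ over the emitting set is at most $Ca^d$. That set has measure comparable to $a^d$, so Lebesgue differentiation gives the bound.

Now let $K$ be a large constant. If $v$ is fast and $g(t,x,v)>K$, then the exit value $g_+$ of its flight satisfies $g_+\ge cg$. Hence $g_+\log(g_+/j)-g_++j\ge c\,g\log g$. Therefore
$$\int_{|v|\ge r,\ g>K}g\log g\,d\pi\le C\varepsilon\quad\text{for a.e. }t\in J.\tag{6.5}$$

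**Step 3: slow velocities.** Fix $(t,x)\in J\times\Omega$, and put $e=\int_{|v|\ge r}(w-\bar w)^2M\,dv$. For slow $v$, consider the wide collisions with $2\le|z|\le3$. The speeds of $v_*,v',v'_*$ then lie in $[\frac12,4]$.

By (2.1) and $\rho\le L$, we have $g',g'_*\le C$ on at least half of these collisions. By (6.4), $g_*\ge c$. On that half,
$$|w-\bar w|\le C\big(|ww_*-w'w'_*|+|w'-\bar w|+|w'_*-\bar w|+|w_*-\bar w|\big).$$
Square and integrate, using (B2) and (2.1). This gives $(w(v)-\bar w)^2\le C(q(v)+e)$.

If also $g(v)>K$, then on the same collisions
$$(gg_*-g'g'_*)\log\frac{gg_*}{g'g'_*}\ge c\,g\log g .$$
Consequently
$$\int_{|v|<r}\big[(w-\bar w)^2+\mathbf 1_{g>K}\,g\log g\big]M\,dv\le C\big(D(F(t,x,\cdot))+e\big).\tag{6.6}$$

**Step 4: conclusion.** By (6.3) and (6.6), $\int_J\int(w-\bar w)^2\,d\pi\,dt\le C\varepsilon$. Since $\int w^2\,d\pi=1$, also $|\bar w-1|^2\le C\varepsilon$. Moreover,
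$$h(g)\le C_K(w-1)^2+\mathbf 1_{g>K}\,g\log g .$$
Together with (6.5) and (6.6), this proves (6.1).

Let $R(t)=\int_t^\infty\mathcal D$. The entropy inequality gives $R(t)\le H(t)$ for almost every $t$. By (6.1),
$$R(t_0+3\tau)\le\int_JH\,dt\le C\big(R(t_0-3\tau)-R(t_0+3\tau)\big).$$
So $R$ decays exponentially. Finally, for large $t$,
$$H(t)\le\int_{t-1}^tH\,ds\le CR(t-1-3\tau)\le Ce^{-ct}.\qquad∎$$

## References

[AG] K. Aoki, F. Golse, On the speed of approach to equilibrium for a collisionless gas, *Kinet. Relat. Models* 4 (2011); arXiv:1009.3004.

[AN] L. Arkeryd, A. Nouri, Boltzmann asymptotics with diffuse reflection boundary conditions, *Monatsh. Math.* 123 (1997).

[BC] A. Bobylev, C. Cercignani, On the rate of entropy production for the Boltzmann equation, *J. Stat. Phys.* 94 (1999).

[BD] F. Bouchut, L. Desvillettes, A proof of the smoothing properties of the positive part of Boltzmann's kernel, *Rev. Mat. Iberoamericana* 14 (1998).

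[Be] A. Bernou, A semigroup approach to the convergence rate of a collisionless gas, arXiv:1911.03228.

[BF] A. Bernou, N. Fournier, A coupling approach for the convergence to equilibrium for a collisionless gas, arXiv:1910.02739.

[BLR] M. Blum, M. Luby, R. Rubinfeld, Self-testing/correcting with applications to numerical problems, *J. Comput. System Sci.* 47 (1993).

[De] L. Desvillettes, Convergence to equilibrium in large time for Boltzmann and B.G.K. equations, *Arch. Rational Mech. Anal.* 110 (1990).

[DL] R. DiPerna, P.-L. Lions, *Ann. of Math.* 130 (1989), 321–366; *Arch. Rational Mech. Anal.* 114 (1991), 47–55.

[DV] L. Desvillettes, C. Villani, On the trend to global equilibrium for spatially inhomogeneous kinetic systems: the Boltzmann equation, *Invent. Math.* 159 (2005).

[DW] R. Duan, Y. Wang, The Boltzmann equation with large-amplitude initial data in bounded domains, arXiv:1703.07978.

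[Ev] S. N. Evans, Stochastic billiards on general tables, *Ann. Appl. Probab.* 11 (2001).

[GMM] M. Gualdani, S. Mischler, C. Mouhot, Factorization of non-symmetric operators and exponential H-theorem, *Mém. Soc. Math. Fr.* 153 (2017).

[Gu] Y. Guo, Decay and continuity of the Boltzmann equation in bounded domains, *Arch. Ration. Mech. Anal.* 197 (2010).

[HJKLP] L. He, J.-C. Jiang, J. Kim, D. Lee, S. Park, A kinetic concentration criterion for large-data Boltzmann dynamics, arXiv:2610.12093.

[JLM] N. Jiang, C. D. Levermore, N. Masmoudi, Remarks on the acoustic limit for the Boltzmann equation, arXiv:0903.5086.

[KLT] H.-W. Kuo, T.-P. Liu, L.-C. Tsai, Free molecular flow with boundary effect, *Comm. Math. Phys.* 318 (2013).

[Le] D. Lee, Constructive trend to equilibrium for low-regularity Boltzmann and BGK equations, arXiv:2611.23902.

[Li] P.-L. Lions, Compactness in Boltzmann's equation via Fourier integral operators and applications I, *J. Math. Kyoto Univ.* 34 (1994).

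[Mi] S. Mischler, Kinetic equations with Maxwell boundary conditions, *Ann. Sci. Éc. Norm. Supér.* 43 (2010).

[MS] N. Masmoudi, L. Saint-Raymond, From the Boltzmann equation to the Stokes–Fourier system in a bounded domain, *Comm. Pure Appl. Math.* 56 (2003).

[PW] A. Pulvirenti, B. Wennberg, A Maxwellian lower bound for solutions to the Boltzmann equation, *Comm. Math. Phys.* 183 (1997).

[Vi] C. Villani, Hypocoercivity, *Mem. Amer. Math. Soc.* 202 (2009).
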